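\documentclass[11pt]{amsart}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\rng}{rng}
\DeclareMathOperator{\dist}{dist}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\N}{\mathbb{N}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathfrak{Z}}
\newcommand{\e}{\varepsilon}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\title{An indecomposable twisted Hilbert space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct an extension $\Z$ of $\ell_2$ by $\ell_2$ on which every bounded operator is the sum of a scalar and a strictly singular operator. Thus a twisted Hilbert space can be indecomposable, be isomorphic to none of its proper subspaces, and admit no complex structure.
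\end{abstract}

\maketitle

\section{Introduction}

P.~Enflo, J.~Lindenstrauss and G.~Pisier showed in \cite{ELP}, answering a question of R.~Palais, that a Banach space $Z$ need not be isomorphic to a Hilbert space even if it has a subspace $Y$ such that both $Y$ and $Z/Y$ are. Spaces with such a subspace are called twisted Hilbert spaces. N.J.~Kalton and N.T.~Peck \cite{KP} described them by means of quasi-linear maps on $\ell_2$ and produced the best known example, the space $Z_2$. A twisted Hilbert space is always superreflexive, and each of its infinite dimensional subspaces contains a copy of $\ell_2$. On the other hand, it has an unconditional basis only when it is isomorphic to a Hilbert space \cite{K2}. An account of the theory is given in \cite{CC}.

The standard examples carry many operators. The space of \cite{ELP} is an $\ell_2$-sum of finite dimensional spaces. The spaces defined by centralizers on $\ell_2$, which include $Z_2$ and those obtained by interpolating sequence lattices \cite{K1}, have an unconditional decomposition into two-dimensional subspaces. The space $Z_2$ is moreover isomorphic to its square, and its operators form a noncommutative algebra even modulo the strictly singular ones; see \cite{CGP}, \cite{CF}. Complex structures and the hyperplane problem in this class of spaces were studied in \cite{CCFM}, where it was shown that on twisted Hilbert spaces given by interpolation of lattices certain complex structures of $\ell_2$ fail to extend. Twisted sums coming from interpolation scales of hereditarily indecomposable spaces were considered in \cite{CFG}.

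At the opposite end lie the spaces with few operators, that is, those on which every operator is a scalar plus a strictly singular operator. The first one is due to W.T.~Gowers and B.~Maurey \cite{GM}, and V.~Ferenczi \cite{F} found a uniformly convex one. These spaces contain no unconditional basic sequence, but it is now known that having few operators says little about subspaces. Such a space can contain $\ell_2$ \cite{AR}, \cite{AFHO}, and it can be saturated with unconditional sequences \cite{AM}. A.~Manoussakis, A.~Pelczar-Barwacz and M.~\'Swi\c{e}tek \cite{MPS} obtained unconditional saturation even together with the scalar-plus-compact property of \cite{AH}.

This leads to the question whether a twisted Hilbert space, which is assembled from just two Hilbertian pieces, can have few operators, or at least be indecomposable. To the best of our knowledge no such example was known. We give one here. We construct a real Banach space $\Z$, an isometric embedding $j:\ell_2\to\Z$ and a quotient map $q:\Z\to\ell_2$ with $\ker q=j(\ell_2)$, which have the following properties.
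\begin{enumerate}
\item Each bounded operator on $\Z$ equals $\lambda I+S$, where $\lambda\in\R$ and $S$ is strictly singular. The operators $Sj$, $qS$ and $S^2$ are compact.
\item The space $\Z$ has a Schauder basis and is isomorphic to its dual.
\item Given in advance a nondecreasing unbounded function $f:\N\to[1,\infty)$, one can arrange that every $N$-dimensional subspace of $\Z$ is $18f(N)$-isomorphic to $\ell_2^N$.
\end{enumerate}

By (1) the space $\Z$ is indecomposable, is not isomorphic to any proper subspace or proper quotient of itself, and has no complex structure. Strict singularity in (1) cannot be improved to compactness, since on any extension of $\ell_2$ by $\ell_2$ the operator $jq$ is non-compact and has square zero. The function $f$ in (3) cannot be bounded, for then $\Z$ would be isomorphic to a Hilbert space. Our method gives no information about $Z_2$ itself.

The conditional part of the construction has a parallel in \cite{MPS} and \cite{AM}. In those papers some components of a special functional can be exchanged for compatible ones, which have the same weights and position but different coefficients. The operators are then identified by running one dependent sequence along two block sequences at once, with the same coefficients on both, so that the result is large on one of them and small on the other. We make a similar comparison in Hilbert space. There is no tree-analysis in this setting, and we use instead the almost orthogonal asymptotic sets of E.~Odell and Th.~Schlumprecht \cite{OS}. The weight of a vector is read off from its modulus alone, which is what allows two different block sequences to receive the same weights. The coding goes back to \cite{MR}, and its use over a system of asymptotic sets to \cite{GM}. The Bourgain--Delbaen part of \cite{MPS} is not needed.

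The obstacle is that the usual recursive definition of a norming set offers no way of keeping a subspace and the corresponding quotient Hilbertian. We replace recursion by addition. The special vectors of one fixed length generate a convex set, and summing the nearest point maps onto its dilates gives a bounded, almost linear map. This map acts as a large scalar on special vectors and nearly vanishes on vectors almost orthogonal to all of them. It is a discrete relative of the derivations of real interpolation theory \cite{JRW}. Each such map alone defines a trivial twisted sum, and $\Z$ is defined by a weighted series of them. Building a nontrivial twisted sum from trivial ones is the idea of \cite{ELP}. There the pieces live on orthogonal subspaces, whereas ours all act on the same space and are separated only by scale.

Section 2 describes the general twisted sums and the maps associated with convex sets. In Section 3 we introduce weights and special sequences and define $\Z$. Section 4 deals with dependent sequences. Property (1) is proved in Section 5 and property (3) in Section 6. Apart from standard facts, the only external result we use is Theorem \ref{OS}.

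\section{The base twisted sum $Z_\Omega$}

This section contains the part of the construction which involves no coding.

All spaces are real, operators are bounded and linear, and subspaces of Banach spaces are closed. We write $H=\ell_2$, with norm $\|\cdot\|_2$ and unit vector basis $(e_r)_r$. For $x\in H$ we denote by $|x|$ its coordinatewise modulus, by $\rng x$ the smallest interval of $\N$ containing $\supp x$, and by $Ex$ the restriction of $x$ to an interval $E\subset\N$, which may be infinite. We write $x<y$ if $\max\supp x<\min\supp y$. Recall that an operator defined on $H$ is compact if and only if it tends to zero along every normalized block sequence.

\subsection{Definition}

\begin{definition}
Let $\e>0$. A map $\Omega:c_{00}\to c_{00}$ is called $\e$-symmetric if for all $x,y\in c_{00}$, $t\in\R$ and all intervals $E\subset\N$ we have $\Omega(tx)=t\Omega x$, $\supp\Omega x\subset\rng x$ and
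\begin{equation}\label{sym}
|\ip{\Omega x}{Ey}-\ip{Ex}{\Omega y}|\le\e\|x\|_2\|y\|_2.
\end{equation}
\end{definition}

\begin{lemma}\label{additive}
If $\Omega$ is $\e$-symmetric, $x_1,\dots,x_n\in c_{00}$ and $x=\sum_ix_i$, then
$$
\Big\|\Omega x-\sum_i\Omega x_i\Big\|_2\le\e\Big(\|x\|_2+\sum_i\|x_i\|_2\Big).
$$
\end{lemma}
\begin{proof}
Let $y\in c_{00}$ be a unit vector. By \eqref{sym} with $E=\N$, the number $\ip{x}{\Omega y}=\sum_i\ip{x_i}{\Omega y}$ is within $\e\|x\|_2$ of $\ip{\Omega x}{y}$ and within $\e\sum_i\|x_i\|_2$ of $\sum_i\ip{\Omega x_i}{y}$.
\end{proof}

Fix a $1$-symmetric map $\Omega$. For $z=(a,x)$ and $z'=(b,y)$ in $c_{00}\oplus c_{00}$ put
$$
\rho(z)=\|a-\Omega x\|_2+\|x\|_2,\qquad \omega(z,z')=\ip{a}{y}-\ip{x}{b},\qquad \|z\|=\sup\{\omega(z,z'):\rho(z')\le1\}.
$$
Here $\rho$ is the quasi-norm of \cite{KP} and $\omega$ is the skew-symmetric form of \cite{KS}. We also write
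$$
ja=(a,0),\qquad q(a,x)=x,\qquad \hat x=(\Omega x,x).
$$

\begin{proposition}\label{base}
The function $\|\cdot\|$ is a norm and $\|z\|\le\rho(z)\le3\|z\|$. The completion $Z_\Omega$ of $c_{00}\oplus c_{00}$ in this norm has the following properties.
\begin{enumerate}
\item[(i)] The maps $j$ and $q$ extend to an isometric embedding $H\to Z_\Omega$ and a surjection $Z_\Omega\to H$ with $\|qz\|_2=\dist(z,jH)$. Moreover $\|\hat x\|=\|x\|_2$ for $x\in c_{00}$. In particular $Z_\Omega$ is a twisted Hilbert space, and so it is reflexive.
\item[(ii)] The form $\omega$ extends to $Z_\Omega$ and satisfies $|\omega(z,z')|\le3\|z\|\|z'\|$ and $\omega(ja,z)=\ip{a}{qz}$. The map $z\mapsto\omega(z,\cdot)$ is an isomorphism of $Z_\Omega$ onto its dual.
\item[(iii)] The spaces $\operatorname{span}\{(e_r,0),(0,e_r)\}$, $r\in\N$, form a shrinking finite dimensional decomposition (FDD) of $Z_\Omega$, and $Z_\Omega$ has a basis.
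\end{enumerate}
\end{proposition}
\begin{proof}
For $z=(a,x)$, $z'=(b,y)$ and an interval $E$ we have
\begin{equation}\label{expand}
\omega((Ea,Ex),z')=\ip{a-\Omega x}{Ey}-\ip{Ex}{b-\Omega y}+\big(\ip{\Omega x}{Ey}-\ip{Ex}{\Omega y}\big).
\end{equation}
By \eqref{sym} the modulus of the right-hand side is at most $\rho(z)\rho(z')$. Hence $\|(Ea,Ex)\|\le\rho(z)$, and in particular $\|z\|\le\rho(z)$. Now take $E=\N$ in \eqref{expand} and test with $z'=jb$ and $z'=\hat y$, where $b,y$ are unit vectors. This gives
$$
\|x\|_2\le\|z\|,\qquad \|a-\Omega x\|_2\le\|z\|+\|x\|_2 .
$$
Thus $\rho(z)\le3\|z\|$, $\|ja\|=\|a\|_2$ and $\|\hat x\|=\|x\|_2$. Being a supremum of linear functionals over a symmetric set, $\|\cdot\|$ is a norm.

Since $z-j(a-\Omega x)=\hat x$, the equality $\|qz\|_2=\dist(z,jH)$ holds on $c_{00}\oplus c_{00}$, and by continuity everywhere. So $q$ induces an isometry of $Z_\Omega/jH$ onto $H$, which proves (i).

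We have $|\omega(z,z')|\le\|z\|\rho(z')\le3\|z\|\|z'\|$, and the functional $\omega(z,\cdot)$ has norm at least $\|z\|$. If $z'$ is annihilated by all these functionals, then $z'=0$ by skew-symmetry. Reflexivity now gives (ii).

Finally, the projections $(a,x)\mapsto(Ea,Ex)$ have norm at most $3$, so we have an FDD. It is shrinking by reflexivity, and it can be refined to a basis because its summands are two-dimensional.
\end{proof}

Supports in $Z_\Omega$ always refer to this FDD. Note that $jx$ and $\hat x$ are supported in $\rng x$.

\begin{remark}\label{lift}
If $(z_r)$ is weakly null in $Z_\Omega$ and $qz_r\to0$, then by (i) there are $a_r\in H$ with $z_r-ja_r\to0$. The sequence $(a_r)$ is weakly null in $H$.
\end{remark}

\subsection{Maps associated with convex sets}

The next proposition is a kind of Urysohn lemma for almost linear maps. The point is that the constant of symmetry does not depend on $m$.

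\begin{proposition}\label{urysohn}
Let $K$ be a nonempty closed convex symmetric subset of the unit ball of $H$ such that $EK\subset K$ for all intervals $E$, and let $m\in\N$. There is a $2$-symmetric map $\Phi$ with values in $\operatorname{span}K$ such that for every unit vector $x\in c_{00}$
\begin{enumerate}
\item[(i)] $\|\Phi x\|_2\le m$,
\item[(ii)] $\Phi x=mx$ if $x\in K$,
\item[(iii)] $\|\Phi x\|_2\le3$ if $|\ip{g}{x}|\le2^{-m}$ for all $g\in K$.
\end{enumerate}
\end{proposition}
\begin{proof}
For $t>0$ let $\pi_tx$ be the point of $tK$ nearest to $x$, and put $\gamma_t(x)=\ip{\pi_tx}{x-\pi_tx}$. The variational characterization of the nearest point and the symmetry of $K$ give
\begin{equation}\label{var}
|\ip{g}{x-\pi_tx}|\le\gamma_t(x)\qquad\text{for all }g\in tK.
\end{equation}
In particular $\gamma_t(x)\ge0$, that is,
\begin{equation}\label{short}
\|\pi_tx\|_2^2\le\ip{\pi_tx}{x}.
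\end{equation}
The map $\pi_t$ is odd. If $E=\rng x$, then $E\pi_tx$ belongs to $tK$ and is at least as close to $x$ as $\pi_tx$ is. Hence $\supp\pi_tx\subset\rng x$.

For unit vectors $x\in c_{00}$ define
$$
\Phi x=\sum_{s=0}^{m-1}\pi_{2^s}x,
$$
and extend $\Phi$ to $c_{00}$ by homogeneity. Property (ii) is clear and (i) follows from \eqref{short}. Under the assumption of (iii), \eqref{short} gives $\|\pi_{2^s}x\|_2^2\le2^{s-m}$, so $\|\Phi x\|_2\le\sum_{r\ge1}2^{-r/2}<3$.

It remains to check \eqref{sym} for unit vectors $x,y$. As $E\pi_tx$ and $E\pi_ty$ lie in $tK$, we get from \eqref{var}
\begin{equation}\label{onescale}
|\ip{\pi_tx}{Ey}-\ip{Ex}{\pi_ty}|=|\ip{E\pi_tx}{y-\pi_ty}-\ip{x-\pi_tx}{E\pi_ty}|\le\gamma_t(y)+\gamma_t(x).
\end{equation}
Applying \eqref{var} to $g=2\pi_{t/2}x$ we obtain $\ip{\pi_{t/2}x}{x-\pi_tx}\le\gamma_t(x)/2$. Therefore
$$
\|x-\pi_{t/2}x\|_2^2\ge\|x-\pi_tx\|_2^2+2\ip{\pi_tx-\pi_{t/2}x}{x-\pi_tx}\ge\|x-\pi_tx\|_2^2+\gamma_t(x).
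$$
These inequalities telescope to $\sum_{s=0}^{m-1}\gamma_{2^s}(x)\le\|x-\pi_{1/2}x\|_2^2\le1$. The same holds for $y$, and summing \eqref{onescale} over $t=2^s$ completes the proof.
\end{proof}

\section{The space $\Z$}

We now choose the convex sets to which Proposition \ref{urysohn} will be applied.

Define integers $R_k,L_k$ recursively by
\begin{equation}\label{RL}
R_k=3+2\sum_{l<k}L_l,\qquad L_k=kR_k^2,\qquad k\in\N.
\end{equation}
Then pick integers $m_k$ inductively, so large that the numbers $\e_k=L_k/m_k$ and $n_k=4^{m_k+1}$ satisfy
\begin{equation}\label{eps}
\e_1\le\frac14,\qquad \e_{k+1}\le\frac{\e_k}{n_k}.
\end{equation}
In particular $n_k\ge16$ and $\sum_{l>k}\e_l\le2\e_{k+1}$ for all $k\ge0$.

\subsection{Weights}

We use the solution of the distortion problem in the following form. The estimate for moduli is the one obtained in the proof of Theorem 1.2 in Section 3 of \cite{OS}; see also \cite[Chapter 13]{BL}.

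\begin{theorem}[Odell--Schlumprecht]\label{OS}
There are numbers $\theta_p\searrow0$ and subsets $C_p$, $p\in\N$, of the unit sphere of $\ell_2$ such that
\begin{enumerate}
\item[(i)] $\dist(C_p,Y)=0$ for every $p$ and every infinite dimensional subspace $Y\subset\ell_2$,
\item[(ii)] $\ip{|w|}{|w'|}\le\theta_{\min\{p,p'\}}$ whenever $w\in C_p$, $w'\in C_{p'}$ and $p\ne p'$.
\end{enumerate}
\end{theorem}

\begin{definition}
A block pair is a sequence $(x_r,y_r)_{r\in\N}$ of pairs of unit vectors of $c_{00}$ such that the sets $\supp x_r\cup\supp y_r$ are successive. It is called orthogonal if $\ip{x_r}{y_r}=0$ for all $r$. A common block of $(x_r,y_r)_r$ is a pair
$$
(u,v)=\Big(\sum_ra_rx_r,\ \sum_ra_ry_r\Big),
$$
where $(a_r)$ is finitely supported and $\sum_ra_r^2=1$.
\end{definition}

The vectors $u,v$ of a common block have norm one, and they are orthogonal if the block pair is.

\begin{lemma}\label{weights}
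For every $0<\eta<1$ there are sets $D_p$, $p\in\N$, of unit vectors of $c_{00}$ such that
\begin{enumerate}
\item[(W1)] $\ip{|x|}{|y|}\le\eta$ whenever $x\in D_p$, $y\in D_{p'}$ and $p\ne p'$,
\item[(W2)] for each $p$, every block pair has a common block $(u,v)$ with $u,v\in D_p$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $\theta=\eta/9$. Discarding finitely many of the sets $C_p$, we may assume that $\theta_p\le\theta$ for all $p$. Let $D_p$ consist of the unit vectors $x\in c_{00}$ such that $|x|\le2|w|+g$ for some $w\in C_p$ and some $g\ge0$ with $\|g\|_2\le\theta$. For $x,y$ as in (W1) we get $\ip{|x|}{|y|}\le4\theta+4\theta+\theta^2\le\eta$.

Given a block pair, let $w_r$ be the normalization of $|x_r|+|y_r|$. Then $(w_r)$ is an orthonormal block sequence and $|x_r|,|y_r|\le2w_r$. By Theorem \ref{OS}(i) there are $w\in C_p$ and a finitely supported unit vector $w'=\sum_ra_rw_r$ with $\|w-w'\|_2\le\theta/2$. The common block with coefficients $(a_r)$ satisfies $|u|,|v|\le2|w'|\le2|w|+2|w-w'|$. Hence $u,v\in D_p$.
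\end{proof}

\subsection{Special sequences}

For each $k$ let $(D^k_p)_p$ be the sets given by Lemma \ref{weights} for $\eta_k=n_k^{-2}$. We think of $p$ as the weight of the elements of $D^k_p$.

Let $\mathcal Q$ be the set of all finite sequences of unit vectors of $c_{00}$, including the empty one. By separability there is a coding function $\sigma_k:\mathcal Q\to\N$ such that
\begin{equation}\label{coding}
\sigma_k(u_1,\dots,u_d)=\sigma_k(u'_1,\dots,u'_{d'})\quad\Longrightarrow\quad d=d'\ \text{ and }\ \|u_i-u_i'\|_2\le\eta_k\ \text{ for all }i\le d.
\end{equation}
Indeed, split the sequences of each length into countably many sufficiently small cells, and enumerate all the cells.

\begin{definition}
A sequence $u_1<\dots<u_{n_k}$ of unit vectors of $c_{00}$ supported in $[k,\infty)$ is called $k$-special if
$$
u_i\in D^k_{p_i},\quad\text{where }\ p_i=\sigma_k(u_1,\dots,u_{i-1}),\qquad i=1,\dots,n_k.
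$$
A sequence $v_1<\dots<v_{n_k}$ is compatible with it if $v_i\in D^k_{p_i}$ for all $i$.
\end{definition}

For a block sequence $(u_i)_{i\le n_k}$ of unit vectors we write $\bar u=n_k^{-1/2}\sum_iu_i$, which is again a unit vector. Let $K_k$ be the closed convex hull of all vectors $\pm E\bar u$, where $(u_i)$ is $k$-special and $E$ is an interval. Special sequences exist by (W2), and $K_k$ satisfies the assumptions of Proposition \ref{urysohn}.

\begin{lemma}\label{small}
Let $g\in K_k$.
\begin{enumerate}
\item[(a)] If $x\in D^k_p$ for some $p$, then $|\ip{g}{x}|\le2^{-m_k}$.
\item[(b)] If $(v_i)$ is compatible with a $k$-special sequence $(u_i)$ and $\ip{u_i}{v_i}=0$ for all $i$, then $|\ip{g}{\bar v}|\le2^{-m_k}$.
\end{enumerate}
\end{lemma}
\begin{proof}
Write $n=n_k$ and $\eta=n^{-2}$. We may assume that $g=n^{-1/2}\sum_iEu_i'$ for a $k$-special sequence $(u_i')$ with weights $(p_i')$. These weights are distinct by \eqref{coding}. So in (a), (W1) gives $|\ip{g}{x}|\le n^{-1/2}(1+n\eta)\le2n^{-1/2}=2^{-m_k}$.

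In (b) let $(p_i)$ be the weights of $(u_i)$. We have
$$
\ip{g}{\bar v}=\frac1n\sum_{i,l\le n}\ip{Eu_i'}{v_l}.
$$
Let $i_0$ be the largest index with $p'_{i_0}=p_{i_0}$; it exists since $p_1'=p_1$. If $i\ne l$, or if $i=l>i_0$, then $p_i'\ne p_l$, and the corresponding term has modulus at most $\eta$ by (W1). The term with $i=l=i_0$ has modulus at most $1$. If $i=l<i_0$, then $\|u_i'-u_i\|_2\le\eta$ by \eqref{coding}, so
$$
|\ip{Eu_i'}{v_i}|\le\eta+|\ip{Eu_i}{v_i}|.
$$
For all but at most two indices $i$ the vector $Eu_i$ equals $0$ or $u_i$, and then $\ip{Eu_i}{v_i}=0$. Altogether $|\ip{g}{\bar v}|\le(n^2\eta+3)/n=4/n\le2^{-m_k}$.
\end{proof}

Let $\Phi_k$ be the map given by Proposition \ref{urysohn} for $K_k$ and $m_k$. The vector $\Phi_kx$ is supported in $[k,\infty)\cap\rng x$. Hence for each $x\in c_{00}$ only finitely many terms of the series
$$
\Omega x=\sum_{k=1}^\infty\e_k\Phi_kx
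$$
are nonzero. Since $2\sum_k\e_k\le1$, the map $\Omega$ is $1$-symmetric.

\begin{definition}
The space $\Z$ is the space $Z_\Omega$ associated with this map.
\end{definition}

By Proposition \ref{base}, $\Z$ is a twisted Hilbert space with property (2) of the Introduction.

\section{Dependent sequences}

Here we turn Lemma \ref{small} into norm estimates in $\Z$, and these into a restriction on bounded bilinear forms. For block sequences $(u_i)_{i\le n_k}$ and $(v_i)_{i\le n_k}$ of unit vectors we write
$$
U=n_k^{-1/2}\sum_i\hat u_i,\qquad V=n_k^{-1/2}\sum_i\hat v_i.
$$
Thus $qU=\bar u$ and $qV=\bar v$.

\begin{lemma}\label{norms}
Let $(u_i)$ be a $k$-special sequence.
\begin{enumerate}
\item[(a)] We have $\|U+L_kj\bar u\|\le R_k$.
\item[(b)] If $(v_i)$ is compatible with $(u_i)$ and $\ip{u_i}{v_i}=0$ for all $i$, then $\|V\|\le R_k$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $n=n_k$. For any block sequence $w=(w_i)_{i\le n}$ of unit vectors put
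$$
\nabla_l(w)=\Phi_l\bar w-n^{-1/2}\sum_i\Phi_lw_i.
$$
The vectors $\Phi_lw_i$, $i\le n$, have disjoint supports, so
\begin{equation}\label{disjoint}
\Big\|n^{-1/2}\sum_i\Phi_lw_i\Big\|_2\le\max_i\|\Phi_lw_i\|_2.
\end{equation}
For $l<k$ we use the resulting bound $\|\nabla_l(w)\|_2\le2m_l$. For $l>k$ we use Lemma \ref{additive}, which gives $\|\nabla_l(w)\|_2\le2(1+\sqrt n)$. By \eqref{eps} we have $\sum_{l>k}\e_l\le1/(2n)$, and therefore
\begin{equation}\label{otherlevels}
\sum_{l\ne k}\e_l\|\nabla_l(w)\|_2\le2\sum_{l<k}L_l+\frac{1+\sqrt n}{n}\le R_k-\frac52.
\end{equation}

Now consider $l=k$. By Lemma \ref{small}(a) and Proposition \ref{urysohn}(iii) we have $\|\Phi_ku_i\|_2\le3$. Also $\Phi_k\bar u=m_k\bar u$, because $\bar u\in K_k$. Using \eqref{disjoint} we get $\|\e_k\nabla_k(u)-L_k\bar u\|_2\le3\e_k\le3/2$. Together with \eqref{otherlevels} this yields
$$
\rho(U+L_kj\bar u)=1+\Big\|L_k\bar u-\sum_l\e_l\nabla_l(u)\Big\|_2\le R_k.
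$$
In (b), both parts of Lemma \ref{small} apply and give $\|\Phi_kv_i\|_2\le3$ and $\|\Phi_k\bar v\|_2\le3$. Hence $\e_k\|\nabla_k(v)\|_2\le6\e_k\le3/2$, and
\[
\rho(V)=1+\Big\|\sum_l\e_l\nabla_l(v)\Big\|_2\le R_k.\qedhere
\]
\end{proof}

\begin{definition}
Let $B$ be a bounded bilinear form on $\Z\times\Z$ and let $(x_r,y_r)_r$ be a block pair. A sequence $(u_i,v_i)_{i\le n_k}$ of common blocks of this pair is called $k$-dependent for $B$ if $(u_i)$ is $k$-special, $(v_i)$ is compatible with $(u_i)$, and
\begin{equation}\label{offdiag}
|B(z,z')|\le\frac1{n_kL_k}\qquad\text{whenever }z\in\{\hat u_i,ju_i\},\ z'\in\{\hat v_l,jv_l\},\ i\ne l.
\end{equation}
\end{definition}

\begin{lemma}\label{exists}
For every $B$ and every $k$, every block pair admits a $k$-dependent sequence.
\end{lemma}
\begin{proof}
Suppose that $(u_l,v_l)_{l<i}$ have been chosen. Since the FDD is shrinking, there is $s\ge k$, larger than all elements of the supports of these vectors, such that the finitely many functionals
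$$
B(\hat u_l,\cdot),\quad B(ju_l,\cdot),\quad B(\cdot,\hat v_l),\quad B(\cdot,jv_l),\qquad l<i,
$$
have norm at most $1/(n_kL_k)$ on the vectors supported in $[s,\infty)$. Apply (W2), with $p=\sigma_k(u_1,\dots,u_{i-1})$, to a tail of the block pair supported in $[s,\infty)$. We obtain a common block $(u_i,v_i)$ with $u_i,v_i\in D^k_p$. The vectors $\hat u_i,ju_i,\hat v_i,jv_i$ have norm one and are supported in $[s,\infty)$, so \eqref{offdiag} is preserved.
\end{proof}

The following proposition is all that we shall need to know about the construction in order to describe the operators.

\begin{proposition}\label{test}
Let $B$ be a bounded bilinear form on $\Z\times\Z$, let $(x_r,y_r)_r$ be a block pair and let $\delta>0$.
\begin{enumerate}
\item[(a)] There is a common block $(u,v)$ with $B(ju,jv)<\delta$.
\item[(b)] If the pair is orthogonal, there is a common block $(u,v)$ with $B(ju,\hat v)<\delta$.
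\item[(c)] If $x_r=y_r$ for all $r$ and the operator $H\ni a\mapsto B(ja,\cdot)\in\Z^*$ is compact, there is a common block $(u,u)$ with $B(\hat u,ju)<\delta$.
\end{enumerate}
\end{proposition}
\begin{proof}
We may assume that $\|B\|\le1$. Fix $k$ with $2/k<\delta$ and write $n,L,R$ for $n_k,L_k,R_k$. Take a $k$-dependent sequence $(u_i,v_i)_{i\le n}$ for $B$. Expanding the sums and using \eqref{offdiag}, we see that each of the numbers
$$
B(U,V),\qquad B(U,j\bar v),\qquad B(j\bar u,V),\qquad B(j\bar u,j\bar v)
$$
is within $1/L$ of the average over $i\le n$ of, respectively,
$$
B(\hat u_i,\hat v_i),\qquad B(\hat u_i,jv_i),\qquad B(ju_i,\hat v_i),\qquad B(ju_i,jv_i).
$$
In particular each of the four numbers has modulus at most $2$. Put $z=U+Lj\bar u$, so that $\|z\|\le R$ by Lemma \ref{norms}(a).

For (a) we use $B(U,j\bar v)+LB(j\bar u,j\bar v)=B(z,j\bar v)\le R$. It follows that
$$
\frac1n\sum_iB(ju_i,jv_i)\le\frac{R+3}{L}.
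$$

For (b) we have $\|V\|\le R$ by Lemma \ref{norms}(b). Hence $B(U,V)+LB(j\bar u,V)=B(z,V)\le R^2$, and
$$
\frac1n\sum_iB(ju_i,\hat v_i)\le\frac{R^2+3}{L}.
$$

In (c) we have $v_i=u_i$. By compactness we may choose the dependent sequence in a tail of the block pair so remote that $\|B(j\bar u,\cdot)\|\le1/L$. Then
$$
B(U,U)+LB(U,j\bar u)=B(U,z)=B(z,z)-LB(j\bar u,z)\le R^2+R,
$$
and so
$$
\frac1n\sum_iB(\hat u_i,ju_i)\le\frac{R^2+R+3}{L}.
$$

As $R\ge3$, each of the three bounds is at most $2R^2/L$, which equals $2/k<\delta$ by \eqref{RL}. Thus in each case one of the pairs $(u_i,v_i)$ is as required.
\end{proof}

\section{Bounded operators on the space $\Z$}

We first determine the action of an operator on the subspace $jH$ and then pass to the quotient by duality. In the next three propositions $T$ is an operator on $\Z$ and $B(z,z')=\omega(Tz,z')$.

\begin{proposition}\label{corner}
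The operator $qTj$ is compact.
\end{proposition}
\begin{proof}
Otherwise there are $\delta>0$ and a normalized block sequence $(x_r)$ in $H$ with $\|qTjx_r\|_2>3\delta$ for all $r$. The sequence $(Tjx_r)$ is weakly null. After passing to a subsequence we can therefore find finitely supported $z_r\in\Z$ such that $\sum_r\|Tjx_r-z_r\|<\delta/3$ and the sets $\supp x_r\cup\supp z_r$ are successive. Then $\|qz_r\|_2\ge2\delta$. Put $y_r=-qz_r/\|qz_r\|_2$.

Let $(u,v)$ be any common block of $(x_r,y_r)_r$, with coefficients $(a_r)$. We have $\omega(z_r,jv)=-\ip{qz_r}{v}=a_r\|qz_r\|_2$, and hence
$$
B(ju,jv)\ge\sum_ra_r^2\|qz_r\|_2-3\sum_r\|Tjx_r-z_r\|\ge\delta.
$$
This contradicts Proposition \ref{test}(a).
\end{proof}

\begin{proposition}\label{distance}
For every normalized block sequence $(x_r)$ in $H$ we have $\dist(Tjx_r,\R jx_r)\to0$.
\end{proposition}
\begin{proof}
Suppose that, along a subsequence, the distance exceeds $3\delta>0$. By Proposition \ref{corner} and Remark \ref{lift} there is a weakly null sequence $(w_r)$ in $H$ with $Tjx_r-jw_r\to0$. Passing to a further subsequence and perturbing $w_r$, we may assume that $w_r\in c_{00}$, that the sets $\supp x_r\cup\supp w_r$ are successive, and that $\sum_r\|Tjx_r-jw_r\|<\delta/3$. The vector
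$$
w_r'=w_r-\ip{w_r}{x_r}x_r
$$
then has norm at least $2\delta$. Put $y_r=w_r'/\|w_r'\|_2$, so that $(x_r,y_r)_r$ is an orthogonal block pair.

For any common block $(u,v)$ with coefficients $(a_r)$ we have $\omega(jw_r,\hat v)=\ip{w_r}{v}=a_r\|w_r'\|_2$. Since $\|\hat v\|=1$, we get
$$
B(ju,\hat v)\ge\sum_ra_r^2\|w_r'\|_2-3\sum_r\|Tjx_r-jw_r\|\ge\delta.
$$
This contradicts Proposition \ref{test}(b).
\end{proof}

\begin{proposition}\label{scalar}
There is $\lambda\in\R$ such that, for $S=T-\lambda I$, both $Sj$ and $qS$ are compact.
\end{proposition}
\begin{proof}
By Proposition \ref{distance} every normalized block sequence in $H$ has a subsequence $(x_r)$ with $Tjx_r-\lambda jx_r\to0$ for some $\lambda$. Let $(x_r')$ and $\lambda'$ be another such sequence and scalar. Passing to subsequences we may assume that $x_1<x_1'<x_2<x_2'<\cdots$. Proposition \ref{distance}, applied to $(x_r+x_r')/\sqrt2$, shows that
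$$
\frac{|\lambda-\lambda'|}{\sqrt2}=\dist\big(\lambda x_r+\lambda'x_r',\ \R(x_r+x_r')\big)\longrightarrow0.
$$
So $\lambda$ does not depend on the sequence, and $Sj$ is compact for $S=T-\lambda I$.

By Proposition \ref{base}(ii) there is an operator $S^\sharp$ on $\Z$ with $\omega(S^\sharp z,z')=\omega(z,Sz')$. By what we have just proved, $(S^\sharp-\mu I)j$ is compact for some $\mu\in\R$. For $a\in H$ and $z\in\Z$ we have
$$
\ip{a}{q(S-\mu I)z}=\omega(ja,(S-\mu I)z)=\omega((S^\sharp-\mu I)ja,z).
$$
Thus $q(S-\mu I)$ has compact adjoint and is itself compact.

It remains to show that $\mu=0$. If not, consider the form $B'(z,z')=-\mu^{-1}\omega(Sz,z')$. It satisfies the compactness assumption of Proposition \ref{test}(c), because $Sj$ is compact. For a unit vector $u\in c_{00}$ we have
$$
B'(\hat u,ju)=\mu^{-1}\ip{qS\hat u}{u}=1+\mu^{-1}\ip{q(S-\mu I)\hat u}{u}.
$$
As $q(S-\mu I)$ is compact and the FDD is shrinking, there is $s$ such that this is at least $1/2$ whenever $\min\supp u\ge s$. This contradicts Proposition \ref{test}(c) for the block pair $(e_r,e_r)_{r\ge s}$.
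\end{proof}

\begin{lemma}\label{singular}
Every infinite dimensional subspace of $\Z$ contains a normalized weakly null sequence $(z_r)$ with $qz_r\to0$.
\end{lemma}
\begin{proof}
We first show that $q$ is strictly singular. Suppose that $q$ is an isomorphism on an infinite dimensional subspace $W$. Let $\Pi$ be the orthogonal projection of $H$ onto $qW$ and put $P=(q|_W)^{-1}\Pi q$. Since $Pj=0$, the scalar assigned to $P$ by Proposition \ref{scalar} is $0$. Hence $qP=\Pi q$ is compact, which is absurd, as it maps $\Z$ onto $qW$.

Now let $W$ be any infinite dimensional subspace. For each $r$, the vectors of $W$ supported in $(r,\infty)$ form an infinite dimensional subspace, which therefore contains a unit vector $z_r$ with $\|qz_r\|_2\le1/r$. The sequence $(z_r)$ is weakly null because the FDD is shrinking.
\end{proof}

\begin{theorem}\label{main}
Every operator on $\Z$ is of the form $\lambda I+S$, where $\lambda\in\R$, the operator $S$ is strictly singular, and $Sj$ and $qS$ are compact. The product of any two strictly singular operators on $\Z$ is compact.
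\end{theorem}
\begin{proof}
Take $\lambda$ and $S$ from Proposition \ref{scalar}. Since $Sj$ is compact, Remark \ref{lift} shows that
\begin{equation}\label{kill}
Sz_r\to0\quad\text{whenever $(z_r)$ is weakly null and $qz_r\to0$.}
\end{equation}
By Lemma \ref{singular}, $S$ is strictly singular.

If $S_1,S_2$ are strictly singular, then their scalars are $0$, so $S_1j$ and $qS_2$ are compact. For a weakly null sequence $(z_r)$ we get $qS_2z_r\to0$, and then $S_1S_2z_r\to0$ by \eqref{kill}. As $\Z$ is reflexive, $S_1S_2$ is compact.
\end{proof}

\begin{corollary}
The twisted Hilbert space $\Z$ is indecomposable. It is not isomorphic to any of its proper subspaces or proper quotients, in particular not to its hyperplanes. It admits no complex structure.
\end{corollary}
\begin{proof}
The map $T\mapsto\lambda$ is a unital algebra homomorphism onto $\R$. So there is no operator $J$ with $J^2=-I$. For a projection $P$ we get $\lambda\in\{0,1\}$, so $P$ or $I-P$ is strictly singular and hence of finite rank.

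If $T$ is an isomorphic embedding or a surjection, then $T^2$ is not compact, so $\lambda\ne0$. Then $T$ is a Fredholm operator of index zero, and consequently it is invertible.
\end{proof}

\begin{remark}
Every operator on the complexification of $\Z$ is of the form $T_1+iT_2$ with $T_1,T_2$ operators on $\Z$. Hence the complexification is a complex twisted Hilbert space with few operators.
\end{remark}

\begin{remark}
There are continuum many pairwise non-isomorphic examples. For an infinite set $A\subset\N$ let $\Z_A$ be the space defined by $\sum_{k\in A}\e_k\Phi_k$. All the proofs above apply to it, with $k$ ranging over $A$. Suppose that $A\setminus A'$ is infinite. For $k\in A\setminus A'$ the bound $\|V\|\le R_k$ holds in $\Z_{A'}$ without any orthogonality assumption, by \eqref{otherlevels} alone. So parts (a) and (b) of Proposition \ref{test} hold for all block pairs and all bounded forms on $\Z_A\times\Z_{A'}$. The proofs of Propositions \ref{corner} and \ref{distance}, the latter with $w_r'=w_r$, then show that $Tj$ is compact for every operator $T:\Z_A\to\Z_{A'}$. Hence every such $T$ is strictly singular. It suffices now to let $A$ run through an almost disjoint family of cardinality continuum.
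\end{remark}

\section{Euclidean structure of the space $\Z$}

Like every twisted Hilbert space, $\Z$ is saturated with copies of $\ell_2$. In our case this is visible from Lemma \ref{singular} and Remark \ref{lift}: a subsequence of $(z_r)$ is a small perturbation of a block sequence of $jH$. We finish by showing that the finite dimensional subspaces of $\Z$ can be made as close to Euclidean as is possible in a space not isomorphic to a Hilbert space.

\begin{theorem}
Let $f:\N\to[1,\infty)$ be nondecreasing and unbounded. The integers $m_k$ can be chosen so that, for every $N$, each $N$-dimensional subspace of $\Z$ is at Banach--Mazur distance at most $18f(N)$ from $\ell_2^N$.
\end{theorem}
\begin{proof}
The numbers $\Lambda_k=1+\sum_{1\le l\le k}L_l$, $k\ge0$, do not depend on the choice of $(m_k)$. Pick $1=N_0<N_1<\cdots$ with $f(N_k)\ge\Lambda_k$. Then choose the $m_k$ so large that, in addition to \eqref{eps}, we have $8\e_k\sqrt{N_k}\le1$.

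By density it is enough to consider a subspace $F\subset c_{00}\oplus c_{00}$ of dimension $N$. Let $N_k\le N<N_{k+1}$. The map $\Omega'=\sum_{l>k}\e_l\Phi_l$ is $4\e_{k+1}$-symmetric. Let $G:qF\to c_{00}$ be the linear map which agrees with $\Omega'$ on an orthonormal basis of $qF$. For $x\in qF$, Lemma \ref{additive} gives
$$
\|\Omega'x-Gx\|_2\le4\e_{k+1}(1+\sqrt N)\|x\|_2\le\|x\|_2.
$$
Since $\|\e_l\Phi_lx\|_2\le L_l\|x\|_2$ for every $l$, we obtain $\|\Omega x-Gx\|_2\le\Lambda_k\|x\|_2$.

Consider the Euclidean norm on $F$ given, for $z=(a,x)$, by
$$
\|z\|_F=\big(\|a-Gx\|_2^2+\Lambda_k^2\|x\|_2^2\big)^{1/2}.
$$
Then
$$
\|z\|\le\rho(z)\le\|a-Gx\|_2+2\Lambda_k\|x\|_2\le3\|z\|_F
$$
and
$$
\|z\|_F\le\|a-\Omega x\|_2+2\Lambda_k\|x\|_2\le2\Lambda_k\rho(z)\le6\Lambda_k\|z\|.
$$
Hence the distance from $F$ to $\ell_2^N$ is at most $18\Lambda_k\le18f(N)$.
\end{proof}

\end{document}
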